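# Hardy spaces of Dirichlet series at the critical line: sharp growth, smoothness, zeros and interpolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Near the line $\operatorname{Re}s=1/2$, the Hardy space $\mathcal H^2$ of Dirichlet series behaves like the classical Hardy space of a half-plane. We determine what happens for $p\ne2$. For $p<2$, the best constant in the local embedding inequality for polynomials of length $N$ is $\exp(\Theta((\log\log N)^{1/3}))$, and we find the exact growth of Blaschke sums. For $p>2$, boundary values have positive Sobolev smoothness, the Blaschke condition does not suffice for zero sets, and the Shapiro–Shields interpolation theorem fails. We compute the critical exponent in each of these three problems. The results hold for ordinary Dirichlet series, and for general Dirichlet series generated by any system of primes obeying a prime number theorem with a mild error term.

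## 1. Introduction

Defant and Schoolmann [DS], extending [HLS] and [Ba], attach Hardy spaces $\mathcal H_p(\lambda)$ to every frequency $\lambda$ by means of Fourier analysis on compact groups. The basic question is which holomorphic functions these spaces contain. They answer it for $p=\infty$ under mild hypotheses. For finite $p\ne2$, little was known even for ordinary Dirichlet series.

### Setting

Let $1<\ell_1<\ell_2<\cdots$ be real numbers, called primes, whose logarithms are linearly independent over $\mathbb Q$ and satisfy
$$\sum_{\log\ell\le\xi}\frac{\log \ell}{\ell}=\xi+\mathrm{const}+O(\xi^{-4}).\tag{1.1}$$
The ordinary primes qualify, and our results are already new for them. The letter $\ell$ denotes a prime and $d$ a finite product of primes. The numbers $\log d$ form a frequency $\lambda$ of natural type in the sense of [DS].

Let $\chi(\ell)$ be independent and uniform on $\mathbb T$, and extend $\chi$ multiplicatively. A polynomial $f(s)=\sum_{d\le N} a_dd^{-s}$ has *length* $N$, *Bohr lift* $\sum a_d\chi(d)$, and norm given by
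$$\|f\|_p^p=\mathbb E\Big|\sum a_d\chi(d)\Big|^p=\lim_{T\to\infty}\frac1{2T}\int_{-T}^T|f(it)|^pdt.$$
The completion $\mathcal H^p$ equals $\mathcal H_p(\lambda)$ for $1\le p<\infty$. Its elements are holomorphic in $\operatorname{Re}s>1/2$. Put
$$E_p(N)=\sup\Big\{\int_0^1|f(\tfrac12+it)|^pdt:\ f\text{ of length }N,\ \|f\|_p\le1\Big\}.$$

### Previous results

The following results concern ordinary series.

For $p=2$ the local theory is classical in every respect. The constant $E_2(N)$ is bounded [HLS]. Every classical $H^2$ function is locally matched by an element of $\mathcal H^2$, up to an analytic error [OSa]. A bounded sequence lies in a zero set exactly when it satisfies the Blaschke condition [Se]. The bounded interpolating sequences are the classical ones [OSe].

For $p<2$, Harper's theorem [Ha] gives $E_p(N)\gtrsim(\log\log N)^{p/4}$, the best lower bound I know of. Allu and Mondal [AM] deduced that $\mathcal H^p$ is not locally contained in the Nevanlinna class. Saksman and Seip [SS, §2] asked whether zero sets satisfy the Blaschke condition.

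For $p>2$, Chen, Fang, Guo, Hou, Shao and Zhou [C+] recently solved the local embedding problem by proving that $E_p(N)$ is bounded. Seip [Se] gave sufficient conditions for zero sets. When $p$ is a power of $2$, they cover bounded sequences with $\sum(\operatorname{Re}s_u-\frac12)^{2/p}<\infty$. I know of no earlier necessary condition beyond Blaschke's. Saksman and Seip [SS, §2] asked to which exponents the Shapiro–Shields interpolation theorem extends.

### New results

**Theorem A.** *Let $0<p<2$.*

1. *There are $c_p,C_p>0$ such that, for all large $N$,*
$$\exp\big(c_p(\log\log N)^{1/3}\big)\le E_p(N)\le\exp\big(C_p(\log\log N)^{1/3}\big).$$
2. *For $f\not\equiv0$ in $\mathcal H^p$, let $B(f,\delta)$ be the sum of $\operatorname{Re}\rho-\frac12$ over the zeros $\rho$ with $\delta<\operatorname{Re}\rho-\frac12\le1$ and $0\le\operatorname{Im}\rho\le1$. Then*
$$\limsup_{\delta\to0}\frac{B(f,\delta)}{(\log(1/\delta))^{1/3}}$$
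*is finite for every such $f$, and positive for some $f$.*

For $2<p<\infty$ put $r=p/2$, $h(z)=z-z\log z$, and
$$\alpha_p=\frac{\log r}{r-1},\qquad \beta_p=\alpha_pe^{1-\alpha_p},\qquad \gamma_p=\frac{1-h(1/\alpha_p)}p .$$
Then $2/p<\alpha_p<\beta_p<1$ and $\gamma_p>0$. In the next three theorems $2<p<\infty$, and sequences $s_u=\sigma_u+it_u$ lie in $\operatorname{Re}s>1/2$.

**Theorem B (smoothness).** *For $f\in\mathcal H^p$ and $0<x\le1$,*
$$\Big(\int_0^1|f'(\tfrac12+x+it)|^2dt\Big)^{1/2}\le C_p\,x^{\gamma_p-1}\|f\|_p .$$
*Hence $t\mapsto f(\frac12+it)$ lies in the Sobolev space $W^{\gamma,2}(0,1)$ for every $\gamma<\gamma_p$. For every $\gamma>\gamma_p$ this fails for some $f\in\mathcal H^p$.*

**Theorem C (zeros).** *If $0<\beta<\beta_p$, then for every bounded sequence with $\sum(\sigma_u-\frac12)^\beta<\infty$ some $f\not\equiv0$ in $\mathcal H^p$ vanishes on the sequence. For every $\beta>\beta_p$ this is false, even for classical interpolating sequences.*

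A bounded sequence $S$ is *interpolating* for $\mathcal H^p$ if $f(s_u)=a_u$ is solvable in $\mathcal H^p$ whenever $\sum|a_u|^p(\sigma_u-\frac12)<\infty$. It is *separated* if $\inf_{u\ne v}|s_u-s_v|/(\sigma_u-\frac12)>0$. Let $\dim S$ be the infimum of those $\alpha>0$ for which
$$\#\{u:\ \delta<\sigma_u-\tfrac12\le2\delta,\ t_u\in I\}\le C_\alpha(|I|/\delta)^\alpha\tag{1.2}$$
for all intervals $I$ and all $0<\delta\le|I|$.

**Theorem D (interpolation).** *Let $S$ be bounded. If $S$ is separated and $\dim S<\alpha_p$, then $S$ is interpolating for $\mathcal H^p$. If $S$ is interpolating for $\mathcal H^p$, then $S$ is separated and $\dim S\le\alpha_p$.*

For example, $\alpha_4=\log2$ and $\beta_4=\frac e2\log 2=0.942\ldots$, where the earlier sufficient exponent was $1/2$. Also
$$4\gamma_4=1-\frac{1+\log\log2}{\log2}=0.086\ldots$$
is the exponent in Erdős's multiplication table problem; compare Ford's extremal product sets [Fo].

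We do not decide the borderline cases $\gamma=\gamma_p$, $\beta=\beta_p$ and $\dim S=\alpha_p$, or the best constants in Theorem A.

**Ideas used from elsewhere.** Restricting Poisson measures to rotation-invariant events, as in Lemma 1, is due to Perfekt [Pe]. The example for Theorem A is suggested by the slowdown of branching Brownian motion with decreasing variance [FZ]. Decomposition by degree is used in [BS], and tilted measures and largest-prime martingales are familiar from [Ha] and [C+]. The product in §8.2 comes from Shapiro and Shields [ShS]. The strategy of matching a classical function by a Dirichlet series follows [OSa] and [Se].

## 2. Preliminaries

From now on we use the variable $w=s-\frac12=x+it$. Thus $f(w)$ is the value of the Bohr lift at $(\ell^{-1/2-w})_\ell$. Vertical translations are isometries. Constants may depend on $p$, on the primes, and on parameters that have been fixed.

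Partial summation from (1.1) gives the following for $Y\ge1$, $x>0$ and $|w|\le10$:
$$\sum_{\log\ell>Y}\ell^{-1-w}=\int_Y^\infty e^{-w\xi}\frac{d\xi}\xi+O(1)=\log^+\frac1{Y|w|}+O(1).\tag{2.1}$$
The first error term has bounded first and second derivatives. So for $|w|\lesssim1/Y$ and $k=1,2$, the $k$th derivative of the sum is $O(|w|^{-k})$.

For $j\ge1$, *level* $j$ is the set $P_j=\{\ell:e^{j-1}<\log\ell\le e^j\}$. Again by (1.1),
$$v_j:=\sum_{\ell\in P_j}\frac1\ell=1+O(e^{-j}),\qquad\Big|\sum_{\ell\in P_j}\ell^{-1+it}\Big|\lesssim\frac{e^{-j}}{|t|}\quad(0<|t|\le1).\tag{2.2}$$
We write
$$Z_j(t)=\sum_{\ell\in P_j}\chi(\ell)\ell^{-1/2+it}.$$

The Cole–Gamelin inequality [CG] states that $|F(\omega)|^p\le\|F\|_p^p\prod(1-|\omega_\ell|^2)^{-1}$ for polynomials $F$ and points $\omega$ of the polydisc. Hence
$$|f(w)|\lesssim(1+1/x)^{1/p}\|f\|_p.\tag{2.3}$$

Finally, for $|\omega|\le1$ and $\chi$ uniform on $\mathbb T$,
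$$\mathbb Ee^{2\operatorname{Re}\bar\omega\chi}\le e^{|\omega|^2},\qquad\frac{e^{2\operatorname{Re}\bar\omega\chi}}{\mathbb Ee^{2\operatorname{Re}\bar\omega\chi}}=1+2\operatorname{Re}\bar\omega\chi+O(|\omega|^2).\tag{2.4}$$
Under this tilted density, $\chi$ has mean $\omega+O(|\omega|^2)$.

## 3. Jensen's inequality at many points

**Lemma 1.** *Fix $0<p<\infty$ and $z\ge1$. Let $Y\ge\max(1,\log 2z)$, $0<\delta\le1/Y$ and $K=1/(Y\delta)$. Let $\mathcal P=\{\ell:\log\ell>Y\}$; if $z=Y=1$, then $\mathcal P$ may instead consist of all primes. Suppose that $w_u=x_u+it_u$ satisfy $\delta/2\le x_u\le3\delta$ and $|t_u|\le2/Y$, with $O(1)$ of the $t_u$ in any interval of length $\delta$. Put $\omega_u=(\sqrt z\,\ell^{-1/2-w_u})_{\ell\in\mathcal P}$. Then every polynomial $F$ in the variables indexed by $\mathcal P$ satisfies*
$$\sum_u|F(\omega_u)|^p\lesssim\|F\|_p^p\cdot\begin{cases}K^z,&z>1,\\ K\exp\big(C(\log K)^{1/3}\big),&z=1.\end{cases}$$

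*Proof.* We may discard all primes beyond a very large bound, since $F$ does not involve them and the instances of (2.1) used below remain valid. Let $m$ be Haar measure, let
$$\Pi_u(\chi)=\prod_{\ell\in\mathcal P}\frac{1-|\omega_{u,\ell}|^2}{|1-\bar\omega_{u,\ell}\chi(\ell)|^2}$$
be the Poisson kernel at $\omega_u$, and let $\Pi=\sum_v\Pi_v$.

Fix $u$ and write $\omega=\omega_u$. Substitute $\chi(\ell)=(\zeta_\ell+\omega_\ell)/(1+\bar\omega_\ell\zeta_\ell)$. Under $\Pi_u\,dm$, the $\zeta_\ell$ are independent and uniform, and
$$\Pi_u=\prod_\ell\frac{|1+\bar\omega_\ell\zeta_\ell|^2}{1-|\omega_\ell|^2}.$$

Let $A$ be an event of probability $q>0$ that is invariant under all diagonal rotations $\zeta\mapsto e^{i\varphi}\zeta$. Let $\nu$ be $\Pi_u\,dm$ conditioned on $A$. Averaging over rotations and using subharmonicity gives
$$\log|F(\omega)|^p\le\int\log|F|^pd\nu .$$
The mean value property and (2.1) likewise give $\int\log\Pi_u\,d\nu=z\log K+O(1)$. Write $|F|^p=(|F|^p/\Pi)(\Pi/\Pi_u)\Pi_u$ and apply Jensen's inequality to the first two factors:
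$$|F(\omega_u)|^p\lesssim q^{-2}K^z\Big(\int|F|^p\frac{\Pi_u}{\Pi}\,dm\Big)\int_A\Pi\,dm.\tag{3.1}$$
Since $\sum_u\Pi_u/\Pi=1$, it remains to bound $q^{-2}\int_A\Pi\,dm$ for a suitable $A$.

For integers $0\le k\le\log K$, let $\mathcal P_k=\{\ell\in\mathcal P:\log\ell>e^{-k}/\delta\}$, and let $\Pi_u^{(k)}$ be the corresponding subproduct of $\Pi_u$. Put
$$S_k=\sum_{\mathcal P_k}\bar\omega_\ell\zeta_\ell,\qquad S_k'=\sum_{\mathcal P_k}\bar\omega_\ell^2\zeta_\ell^2,\qquad A=\{2|S_k|+|S_k'|\le\Gamma_k\text{ for all }k\},$$
with $\Gamma_k$ chosen below. Expanding the logarithm shows that $\log\Pi_u^{(k)}\ge zk-\Gamma_k-C$ on $A$.

Assign to each $v$ an index $k$ with $|w_u+\bar w_v|\asymp e^k\delta$. Each $k$ is used $O(e^k)$ times. For this $k$, (2.1) gives
$$\int\Pi_v\Pi_u^{(k)}dm=\prod_{\mathcal P_k}\frac{1-|\omega_{u,\ell}\omega_{v,\ell}|^2}{|1-\omega_{u,\ell}\bar\omega_{v,\ell}|^2}\lesssim1 .$$
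Therefore
$$\int_A\Pi\,dm\lesssim\sum_ke^{\Gamma_k-(z-1)k}.\tag{3.2}$$

If $z>1$, take $\Gamma_k=C_1+(z-1)k/2$. Since $\mathbb E(|S_k|+|S_k'|)^4\lesssim(k+1)^2$, Markov's inequality gives $q\ge1/2$ for large $C_1$. The sum (3.2) is bounded, and the claim follows.

If $z=1$, put $n=\max(1,\log K)$ and $\Gamma_k=C_1n^{1/3}$. It suffices to show that $q\ge e^{-Cn^{1/3}}$. The increments $S_0,S_1-S_0,\ldots$ are independent and rotation invariant, with bounded variances. Split them into $J\lesssim n^{1/3}$ groups of at most $n^{2/3}$ consecutive increments.

By Kolmogorov's inequality, with probability at least $1/2$ all partial sums within a given group have modulus at most $\varrho=Cn^{1/3}$. Condition on this event and on the earlier groups, whose sum we call $S$. With probability at least $1/3$, the sum $X$ of the group makes an angle at most $\pi/3$ with $-S$. In that case $|S+X|\le\max(|S|,|X|)$.

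Hence $\max|S_k|\le2\varrho$ with probability at least $6^{-J}$. By Hoeffding's inequality,
$$\mathbb P\big(\max|S'_k|>C_2n^{1/3}\big)\le Cn\exp(-cC_2^2n^{2/3})\le\tfrac12\,6^{-J}$$
for large $C_2$. So $q\ge\frac12 6^{-J}$ for large $C_1$. ∎

## 4. Proof of Theorem A

### 4.1. The upper bound

Apply Lemma 1 with $z=Y=1$ to the points $\delta+i(\tau+u\delta)$, $0\le u\le 1/\delta$, and integrate over $0\le\tau\le\delta$. This gives
$$\int_0^1|f(\delta+it)|^pdt\lesssim\exp\big(C(\log(1/\delta))^{1/3}\big)\|f\|_p^p\qquad(f\in\mathcal H^p).\tag{4.1}$$

Suppose that $f$ has length $N$. The function $N^s\sum a_dd^{-s}$ is bounded in $\operatorname{Re}s\le0$, so the $p$th power of its modulus is majorized there by its Poisson integral. Taking vertical means gives $\|f(\cdot-\delta)\|_p\le N^\delta\|f\|_p$. Now apply (4.1) to $f(\cdot-\delta)$ with $\delta=1/\log N$.

### 4.2. The lower bound

Let $J$ be a large integer, $L=J^2$, $n=J^3$ and $\kappa=(1-p/2)/(J-1)$. Define $a_i$ for $1\le i\le J$ by $1/a_i=p/2+\kappa(i-1)$. Thus $a_i$ decreases from $2/p$ to $1$. Put
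$$X_i(t)=\operatorname{Re}\sum_{(i-1)L<j\le iL}(Z_j(t)-v_j),\qquad S_k=\sum_{i\le k}a_iX_i,\qquad U_k=\sum_{i\le k}X_i,$$
and let $M=\max\{S_k(t):0\le k\le J,\ 0\le t\le1\}$. Summation by parts gives
$$U_k=\frac{S_k}{a_k}-\kappa\sum_{1\le i<k}S_i\qquad(k\ge1).\tag{4.2}$$

*First estimate.* At a pair $(k,t)$ attaining $M$, (4.2) gives $U_k(t)\ge pM/2$; this is trivial if $k=0$. By (2.4), $\mathbb Ee^{2U_k(t)}\lesssim e^{-kL}$. Under the measure tilted by $e^{2U_k(t)}$, the derivative $U_k'(t)$ has mean and standard deviation $O(e^{kL})$. Thus
$$\mathbb E\sup_{[0,1]}e^{2U_k}\le\int_0^1\mathbb E\big[e^{2U_k}(1+2|U_k'|)\big]dt\lesssim1 .$$
Summing over $k$ gives
$$\mathbb Ee^{pM}\lesssim J.\tag{4.3}$$

*Second estimate.* Fix $t\in[0,1]$. We have $M-S_i\ge(S_{i-1}-S_i)^+\ge X_i^-$, the negative part of $X_i$. So (4.2) gives
$$2S_J-(2-p)M=2U_J-2\kappa\sum_{1\le i<J}(M-S_i)\le2U_J-2\kappa\sum_{1\le i<J}X_i^-.$$
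Under the measure tilted by $e^{2U_J(t)}$, the $X_i(t)$ are independent. Each is a sum of independent bounded variables, with mean $O(1)$ and variance $L/2+O(1)$. By the Berry–Esseen theorem, $X_i\le-J$ with probability bounded below. Since $\kappa J\ge1-p/2$, each factor $e^{-2\kappa X_i^-}$ has tilted mean at most $e^{-c}$. Therefore
$$\mathbb Ee^{2S_J(t)-(2-p)M}\lesssim e^{-n-cJ}.\tag{4.4}$$

*The example.* Let $t_u=ue^{-n}$ for $0\le u\le e^n$, and let $\varepsilon_u$ be further independent uniform variables on $\mathbb T$. Define $f_J=\sum_u\varepsilon_uG_u$, where $G_u$ has Bohr lift
$$\exp\Big(\sum_{i\le J}a_i\sum_{(i-1)L<j\le iL}(Z_j(t_u)-v_j)\Big).$$
This lift has modulus $e^{S_J(t_u)}$. By Hölder's inequality, (4.3) and (4.4),
$$\begin{aligned}\mathbb E_\varepsilon\|f_J\|_p^p&\le\mathbb E\Big(\sum_ue^{2S_J(t_u)}\Big)^{p/2}\\&\le\Big(\sum_u\mathbb Ee^{2S_J(t_u)-(2-p)M}\Big)^{p/2}\big(\mathbb Ee^{pM}\big)^{1-p/2}\lesssim e^{-c'J}.\end{aligned}\tag{4.5}$$

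On the other hand, (1.1) gives $|\log G_u(w)|\lesssim e^n|w-it_u|$ for $x\ge0$. Moreover $\mathbb E\log|a+\varepsilon b|\ge\log|b|$ for all complex $a,b$. Using the nearest $t_u$, we obtain
$$\mathbb E_\varepsilon\log|f_J(x+it)|\ge-C\qquad(0\le x\le e^{-n},\ 0\le t\le1).\tag{4.6}$$
In particular $\mathbb E_\varepsilon\int_0^1|f_J(it)|^pdt\gtrsim1$.

The homogeneous part of degree $m$ of $G_u$ has $\mathcal H^2$ norm at most $((Cn)^m/m!)^{1/2}$, and modulus at most $(Cn)^m/m!$ on $x\ge0$. Deleting all degrees above $C_1n$, for large $C_1$, therefore changes $f_J$ by $O(e^{-n})$, both in norm and uniformly. The resulting polynomial has length $N_J=\exp(C_1ne^n)$.

Thus $E_p(N_J)\gtrsim e^{c'J}$. Since $\log\log N_J\sim J^3$ and $E_p$ is increasing, part 1 follows.

### 4.3. Zeros

Let $f\not\equiv0$. After transfer to the unit disc, (2.3) shows that $\log^+|f|$ is area integrable. By subharmonicity, so is $\log|f|$. Hence $\log|f|$ is area integrable on bounded parts of the half-plane.

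Take smooth compactly supported functions $\phi,\psi\ge0$, with $\psi=1$ on $[0,1]$. Testing $\Delta\log|f|$ against $(x-\delta)^+\psi(x)\phi(t)$ gives
$$2\pi\sum_{f(x+it)=0}(x-\delta)^+\psi(x)\phi(t)=\int\phi(t)\log|f(\delta+it)|\,dt+O_f(1).\tag{4.7}$$
Choose $\phi=1$ on $[0,1]$. Then (4.1) and Jensen's inequality give $B(f,2\delta)=O((\log(1/\delta))^{1/3})$.

For sharpness, take $\phi$ supported in $[0,1]$ with integral $1$. Let $f=\sum_Je^{c''J}f_J$, where the $f_J$ are independent and $0<c''<c'/p$. By (4.5), $\mathbb E\|f\|_p^p<\infty$. The variables
$$V_J=\frac1J\int\phi(t)\log|f(e^{-J^3}+it)|\,dt$$
are bounded above by $C+\log^+\|f\|_p$, by (4.1). The argument for (4.6) gives $\mathbb EV_J\ge c''-C/J$. By the reverse Fatou lemma, $\limsup V_J>0$ with positive probability. Now (4.7) completes the proof. ∎

## 5. Obstructions for $p>2$

From here on $p=2r>2$. The function $h$ increases on $[0,1]$, and $h(z)<h(1)=1$ for $z\ne1$. We shall use the inequalities $1<e^{1-\alpha_p}<1/\alpha_p<r$ and the identity
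$$r\,h(z/r)=h(z)+(r-1)z\alpha_p.\tag{5.1}$$
Put $\eta_0=\min(1/32,1/\log p)$.

**Proposition 2.** *Fix $1<z<r$. Let $I$ be an interval of length $\eta\le\eta_0$, let $0<\delta\le\eta$, and put $K=\eta/\delta$. Let $w_1,\ldots,w_R$ satisfy $\delta\le x_u\le2\delta$, with $\delta$-separated ordinates $t_u\in I$. Put*
$$\Theta=\eta^{-1/p}\big(R^{1-1/p}K^{h(z)/p}+R^{1/2}K^{h(z/r)/2}\big).$$
*Then, with $\varepsilon_u$ denoting independent random signs,*
$$\Big(R\sum_u|\delta f'(w_u)|^2\Big)^{1/2}\lesssim\Theta\|f\|_p,\qquad\mathbb E\sup_{\|f\|_p\le1}\Big|\sum_u\varepsilon_uf(w_u)\Big|\lesssim\Theta.$$

*Proof.* We may assume that $I$ is centred at $0$ and that $f$ is a polynomial with $\|f\|_p\le1$. Put $Y=1/\eta$ and $y=z/r$.

*Step 1: large primes.* Suppose that $f$ involves only primes with $\log\ell>Y$. We prove both bounds without the factor $\eta^{-1/p}$.

Let $F_m$ be the homogeneous part of degree $m$ of the Bohr lift, so that $\|F_m\|_p\le1$. Set
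$$F^+=\sum_{m\ge y\log K}z^{-m/2}F_m,\qquad F^-=\sum_{m<y\log K}y^{-m/2}F_m.$$
The triangle inequality gives $\|F^+\|_p^p\lesssim K^{-z\log z}$. Orthogonality gives $\|F^-\|_2^2\le K^{-y\log y}$. Moreover $f=f_++f_-$, where
$$f_+(w)=F^+\big((\sqrt z\,\ell^{-1/2-w})_\ell\big),\qquad f_-(w)=F^-\big((\sqrt y\,\ell^{-1/2-w})_\ell\big).$$

By Cauchy's estimate, $|\delta f_+'(w_u)|\le2|f_+(w_u^*)|$ for some $w_u^*$ at distance $\delta/2$ from $w_u$. Lemma 1 therefore gives
$$\sum_u\big(|f_+(w_u)|^p+|\delta f_+'(w_u)|^p\big)\lesssim K^{h(z)}.$$
By Hölder's inequality, $f_+$ contributes $O(R^{1-1/p}K^{h(z)/p})$ to both quantities.

The functionals $F^-\mapsto f_-(w_u)$ on $H^2(\mathbb T^\infty)$ have Gram matrix $k(w_u+\bar w_v)$, where
$$k(w)=\prod_{\log\ell>Y}(1-y\ell^{-1-w})^{-1}.$$
At these points, (2.1) gives $|k(w)|\lesssim K^y$ and $|k''(w)|\lesssim K^y|w|^{-2}$. So the Gram matrix $\delta^2k''(w_u+\bar w_v)$ of the derivative functionals has absolute row sums $O(K^y)$. Hence $\sum|\delta f_-'(w_u)|^2\lesssim K^{h(y)}$.

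Also, for any $|b_u|\le1$, orthogonality of the signs gives
$$\mathbb E\sup_f\Big|\sum_u\varepsilon_ub_uf_-(w_u)\Big|\le K^{-(y\log y)/2}\Big(\sum_uk(2x_u)\Big)^{1/2}\lesssim R^{1/2}K^{h(y)/2}.$$
This proves both bounds, the second one with arbitrary coefficients $|b_u|\le1$ inserted.

*Step 2: small primes.* For general $f$ and $|\zeta|\le8\eta$, substitute $\ell^{-1/2-\zeta}$ for $\chi(\ell)$ whenever $\log\ell\le Y$. This gives a polynomial $f^\zeta$ in the large primes. By the Cole–Gamelin inequality and (1.1),
$$\|f^\zeta\|_p^p\le\prod_{\log\ell\le Y}(1-\ell^{-1+16\eta})^{-1}\lesssim1/\eta.$$
Taylor expansion in $\zeta$ and Cauchy's estimates now give
$$f(w)=\sum_{\nu\ge0}\Big(\frac w{8\eta}\Big)^\nu f_\nu(w),\qquad\|f_\nu\|_p\lesssim\eta^{-1/p},$$
where each $f_\nu$ involves only large primes. Since $|w_u|\le3\eta$, we can apply Step 1 and sum over $\nu$.

Differentiating the powers of $w$ produces an extra term in $\delta f'(w_u)$. By (2.3) it is $O(\eta^{-1/p}K^{1/p-1})$. Since $R\le2K$ and $p>2$, its total contribution is $O(\eta^{-1/p}R^{1/2})=O(\Theta)$. ∎

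### 5.1. The estimate in Theorem B

For $x\ge\eta_0$ use (2.3). Otherwise take $\eta=\eta_0$, $\delta=x$, $z=1/\alpha_p$, and a grid of $R\asymp K$ points. By (5.1), both terms of $\Theta/R$ are $O(x^{\gamma_p})$. Averaging over translates of the grid proves the inequality.

It follows that $f(x+i\cdot)$ converges in $L^2$ on unit intervals as $x\to0$, with error $O(x^{\gamma_p})$. Comparing with the line $x=|\tau|$ gives
$$\|f(i\cdot+i\tau)-f(i\cdot)\|_{L^2(0,1)}\lesssim|\tau|^{\gamma_p}\|f\|_p .$$
This implies membership in $W^{\gamma,2}(0,1)$ for $\gamma<\gamma_p$. It also follows that $f(w)/(1+w)$ belongs to the classical space $H^2$ of the half-plane.

### 5.2. The negative half of Theorem C

Choose $\beta_p<\alpha<\min(\beta,1)$ and consider the points
$$e^{-n}+iue^{-\alpha n},\qquad n\ge1,\quad0\le u\le\eta_0e^{\alpha n}.$$
The $\beta$th powers of their real parts are summable. The points are separated, and they satisfy Carleson's box condition because
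$$\sum_{e^{-n}\le|I|}e^{-n}(1+|I|e^{\alpha n})\lesssim|I|.$$
So they form a classical interpolating sequence.

Suppose that $f\in\mathcal H^p$ vanishes on them. Fix a large $n$ and put $t_u=ue^{-\alpha n}$, so that $R\asymp e^{\alpha n}$. For $z=e^{1-\alpha_p}$, (5.1) gives $h(z)=h(z/r)=\beta_p$. Hence, for $e^{-n}\le x\le e^{-\alpha n}$, Proposition 2 gives
$$\frac1R\sum_u|xf'(x+it_u)|\lesssim e^{-(\alpha-\beta_p)n/p}\|f\|_p .$$
Integrating in $x$ from the zeros shows that $R^{-1}\sum_u|f(e^{-\alpha n}+it_u)|\to0$. By Fatou's lemma, the nontangential limits of $f$ vanish almost everywhere on $[0,\eta_0]$. Since $f/(1+w)\in H^2$, we get $f\equiv0$.

### 5.3. Necessity in Theorem D

By the closed graph theorem, interpolation is possible with $\|f\|_p^p\lesssim\sum|a_u|^px_u$. Interpolate the value $1$ at $w_u$ and $0$ elsewhere. Then (2.3) and Cauchy's estimate give $|w_u-w_v|\gtrsim x_u$, so $S$ is separated.

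The points counted in (1.2) therefore split into $O(1)$ sets with $\delta$-separated ordinates. Since $S$ is bounded and separated, we may assume that $|I|\le\eta_0$ and that $K=|I|/\delta$ is large.

On one such set, with $R$ points, every choice of signs can be interpolated with norm $O((R\delta)^{1/p})$. Proposition 2 and (5.1) give
$$R\lesssim K^{(h(z)-1)/p}\big(R+R^{1/2+1/p}K^{(1/2-1/p)z\alpha_p}\big).$$
Since $h(z)<1$, the first term is absorbed for large $K$. Thus $R\lesssim_zK^{z\alpha_p}$. Letting $z\downarrow1$ gives $\dim S\le\alpha_p$.

## 6. A moment inequality

Call a pair $(\alpha,b)$ with $\alpha>0$ *admissible* if one of the following holds:

* (i) $\alpha<\alpha_p$ and $b=1$;
* (ii) $\alpha<z\alpha_p$ and $b<h(z)$ for some $z\in(1,r)$.

Call measures $\mu_n$ on $\mathbb R$, $n\ge1$, *$\alpha$-dimensional* if
$$\mu_n(I)\le(e^n|I|)^\alpha\quad\text{for all intervals with }e^{-n}\le|I|\le1.$$

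**Proposition 3.** *Let $(\alpha,b)$ be admissible. There are probability weights $\pi_n(d)$, supported on those $d$ with $\log d\le C_0e^n$ whose prime factors satisfy $\log\ell\le e^n$, such that*
$$g_n(t)=\sum_d\pi_n(d)\,d^{1/2+it}\chi(d)$$
*has the following property. For all $\alpha$-dimensional measures $\mu_n$ and all functions $c_n\ge0$,*
$$\mathbb E\Big(\sum_n\int c_n(t)|g_n(t)|^2\frac{d\mu_n(t)}{1+t^2}\Big)^r\lesssim\sum_ne^{-bn}\int c_n^r\,d\mu_n.$$

Put $\theta=1/r$ and $r'=r/(r-1)$. By (5.1) we can fix $y\in(0,1)$ with
$$h(y)-b/r>\alpha/r'.\tag{6.1}$$
In case (i) take $y$ slightly smaller than $\theta$. In case (ii) take $y=z/r$.

**Lemma 4.** *Let $B$ be a finite set of consecutive levels, $v=\sum_{j\in B}v_j$ and $Z=\sum_{j\in B}Z_j(t)$. There are a polynomial $T$ of degree at most $v$, with nonnegative coefficients and $T(v)=1$, and a positive function $M\ge|T|$ on $\mathbb C$, such that $\log M$ is Lipschitz with constant $A=e^{1/y}$ and*
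$$\mathbb EM(Z)^p\le e^{-bv}(1+Ce^{-cv}),\tag{6.2}$$
$$M(\zeta)^2\le C(1+v)e^{-h(y)v}\int e^{2\operatorname{Re}\bar a\zeta-|a|^2v}d\sigma(a)\qquad(\zeta\in\mathbb C).\tag{6.3}$$
*Here $\sigma$ is a probability measure on the closed unit disc. The objects $T,M,\sigma$ do not depend on $t$, and the constants do not depend on $B$.*

*Proof.* For bounded $v$ take $T=M=1$. So let $v$ be large. Write
$$T^*(\zeta)=\sup_{\zeta'}|T(\zeta')|e^{-A|\zeta-\zeta'|}.$$
This operation is sublinear, and $\log T^*$ is $A$-Lipschitz. We take $M=T^*$, where $T$ is a convex combination of the monomials $e_m(\zeta)=(\zeta/v)^m$ with $yv\le m\le v$.

Since $\rho^me^{-A\rho}$ decreases for $\rho\ge m/A$,
$$e_m^*\le|e_m|+\Big(\frac m{Av}\Big)^m.\tag{6.4}$$
The last term is at most $e^{-v}$ when $yv\le m\le v$.

The mean of $e^{2\operatorname{Re}\bar a\zeta}$ over the circle $|a|^2=m/v$ equals $\sum_k|a\zeta|^{2k}/k!^2$. Keep only the term $k=m$ and use Stirling's formula. This shows that $|e_m(\zeta)|^2$ is at most $Cme^{-h(m/v)v}$ times the mean of $e^{2\operatorname{Re}\bar a\zeta-|a|^2v}$ over that circle. As $h$ increases on $[y,1]$, (6.3) holds for every such convex combination. The term $e^{-2v}$ coming from (6.4) is covered by $a=0$.

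For (6.2), start from $\mathbb E|Z|^{2k}\le k!\,v^k$ for integers $k$. Hölder's inequality and Stirling's formula give
$$\|e_m(Z)\|_p\lesssim(1+m)e^{-h(rm/v)v/p}.\tag{6.5}$$
In case (ii), take $T=e_m$ with $m=\lceil yv\rceil$. Then (6.2) follows from (6.4), (6.5) and $b<h(z)$.

In case (i), let $q_m=e^{-\theta v}(\theta v)^m/m!$ and $Q=1-h$. Then
$$\sum_{m\ge0}q_me_m(\zeta)=e^{\theta(\zeta-v)},\qquad q_m\le e^{-2Q(rm/v)v/p}.$$
Let $T$ be the part of this series with $m\in[yv,v]$, normalized so that $T(v)=1$.

Because $y<\theta<1$, every omitted $m$ satisfies $vQ(rm/v)\ge c(v+m)$. So the normalizing factor is $1+O(e^{-cv})$. By (6.4) and (6.5),
$$\begin{aligned}\sum_{m\notin[yv,v]}q_m\|e_m^*(Z)\|_p&\lesssim e^{-v/p}\sum_{m\notin[yv,v]}(1+m)e^{-Q(rm/v)v/p}+e^{-\theta v}\sum_{m\ge0}\Big(\frac{e\theta}A\Big)^m\\&\lesssim e^{-v/p-cv}.\end{aligned}$$
The majorant of the full exponential is its modulus, and $\|e^{\theta(Z-v)}\|_p\le e^{-v/p}$ by (2.4). Sublinearity now gives (6.2). ∎

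The next lemma says that tilting at one point has little effect at distant points.

**Lemma 5.** *Let $0\le j_0<n$, $\tau\in[0,1]$ and $\mathcal T=\{t\in[0,1]:|t-\tau|\ge e^{-j_0-1}\}$. All sums below are over $j_0<j\le n$. Suppose that a function $\Phi\ge0$ of the variables on these levels satisfies*
$$\Phi(\chi')\le\Phi(\chi)\exp\Big(A'\sum_j\Delta_j\Big),\qquad\Delta_j=\sup_{t\in\mathcal T}|Z_j(t;\chi')-Z_j(t;\chi)|.$$
*Then, for all $|a_j|\le1$,*
$$\mathbb E\Big[\Phi\exp\sum_j\big(2\operatorname{Re}\bar a_jZ_j(\tau)-|a_j|^2v_j\big)\Big]\lesssim_{A'}\|\Phi\|_{r'}.$$

*Proof.* By (2.4), the left side is at most $\mathbb E\Phi(\chi')$. Here the $\chi'(\ell)$ are independent, with the tilted laws for $\omega_\ell=a_j\ell^{-1/2-i\tau}$, $\ell\in P_j$.

These laws have densities $1+O(\ell^{-1/2})$. Coupling the arguments by their quantiles, independently for each $\ell$, gives uniform variables $\chi(\ell)$ with $|\chi'(\ell)-\chi(\ell)|\lesssim\ell^{-1/2}$. The $\Delta_j$ are then independent and uniformly bounded.

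For $t\in\mathcal T$, (2.2) shows that $Z_j(t;\chi')-Z_j(t;\chi)$ has mean
$$a_j\sum_{P_j}\ell^{-1+i(t-\tau)}+O\Big(\sum_{P_j}\ell^{-3/2}\Big)=O(e^{j_0-j}).$$
Its centred part $X(t)$ satisfies
$$\mathbb E\sup_{[0,1]}|X|^2\lesssim\int_0^1\mathbb E(|X|^2+|X'|^2)\,dt\lesssim\sum_{P_j}\frac{\log^2\ell}{\ell^2}\lesssim e^{-2j}.$$
Thus $\mathbb E\Delta_j\lesssim e^{j_0-j}$, and
$$\mathbb E\exp\Big(rA'\sum_j\Delta_j\Big)\le\prod_j(1+C\,\mathbb E\Delta_j)\lesssim1.$$
Hölder's inequality finishes the proof. ∎

*Proof of Proposition 3.* Partition the levels $1,\ldots,n$ from the top into the blocks
$$B_i=\{j\ge1:\ n-(i+1)^2<j\le n-i^2\},\qquad0\le i<\sqrt n.$$
Take $T_i,M_i$ from Lemma 4 and write $Z_{B_i}=\sum_{j\in B_i}Z_j$. Define
$$g_n(t)=\prod_iT_i(Z_{B_i}(t)),\qquad W_{(n,t)}=e^{bn/r}\prod_iM_i(Z_{B_i}(t))^2.$$

The coefficients $\pi_n(d)$ are nonnegative and sum to $1$, because $g_n(0)=1$ at $\chi(\ell)=\ell^{-1/2}$. On their support, $\log d\lesssim\sum_i(i+1)e^{n-i^2}\lesssim e^n$. Also $|g_n(t)|^2\le e^{-bn/r}W_{(n,t)}$.

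The errors in (6.2) are summable over the blocks, so $\|W_{(n,t)}\|_r\lesssim1$. The same holds for the correspondingly normalized product over any subfamily of blocks.

By translation invariance and the triangle inequality, we may suppose that the $\mu_n$ live on $[0,1]$. By monotone convergence, we may suppose that only finitely many are nonzero. Regard them as one finite measure $\mu$ on pairs $u=(n,\tau)$. Let $\Lambda<\infty$ be the best constant in
$$\Big\|\int c(u)W_u\,d\mu(u)\Big\|_r\le\Lambda\|c\|_{L^r(\mu)}\qquad(c\ge0).$$
It suffices to bound $\Lambda$ independently of $\mu$.

*Decoupling.* For $u=(n,\tau)$ and $0\le k\le n$, put
$$D(u,k)=\{(n',t):\ n-k\le n'\le n,\ |t-\tau|\le e^{k-n}\},$$
$$N_{u,k}=\int_{D(u,k)\setminus D(u,k-1)}cW\,d\mu,\qquad D(u,-1)=\emptyset .$$
We claim that, uniformly in $u$,
$$\mathbb E\big[W_uN_{u,k}^{r-1}\big]\lesssim e^{-(h(y)-b/r)k+o(k)}\|N_{u,k}\|_r^{r-1}.\tag{6.6}$$

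For $k=0$ this is Hölder's inequality. For $k\ge1$, let $j_0=n-\lfloor\sqrt k\rfloor^2$. Factor $W_u=W^{\rm lo}W^{\rm hi}$ at the block boundary $j_0$, giving $W^{\rm lo}$ the factor $e^{bj_0/r}$. Then $\|W^{\rm lo}\|_r\lesssim1$.

There are at most $\sqrt k$ high blocks. So by (6.3), $W^{\rm hi}$ is at most $Ce^{-(h(y)-b/r)k+o(k)}$ times an average of the exponentials in Lemma 5.

A pair $(n',t)$ contributing to $N_{u,k}$ either has $n'=n-k\le j_0$, or has $|t-\tau|>e^{k-1-n}\ge e^{-j_0-1}$. In the first case $W_{(n',t)}$ does not involve the high levels. Since each $\log M_i$ is $A$-Lipschitz, Lemma 5 applies conditionally on the low levels, with $\Phi=N_{u,k}^{r-1}$ and $A'=2A(r-1)$. Hölder's inequality in the low variables then gives (6.6).

*Closing the estimate.* Let $\Sigma_n=\int cW\,d\mu_n$ and $\Sigma=\sum_n\Sigma_n$. By the mean value theorem,
$$\Sigma^r\le r\sum_n\Sigma_n\Big(\sum_{n'\le n}\Sigma_{n'}\Big)^{r-1}.$$
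For each $u=(n,\tau)$ we have
$$\sum_{n'\le n}\Sigma_{n'}=\sum_{k\le n}N_{u,k}\lesssim\max_k(k+1)^2N_{u,k}.$$
Hence (6.6) and the definition of $\Lambda$ give
$$\mathbb E\Sigma^r\lesssim\Lambda^{r-1}\sum_ke^{-(h(y)-b/r)k+o(k)}\int c(u)\Big(\int_{D(u,k)}c^rd\mu\Big)^{1/r'}d\mu(u).$$

For every $v$, the dimension condition gives $\mu\{u:v\in D(u,k)\}\lesssim(k+1)e^{\alpha k}$. By Hölder's inequality and Fubini's theorem, the last integral is therefore
$$\lesssim\big((k+1)e^{\alpha k}\big)^{1/r'}\|c\|_{L^r(\mu)}^r.$$
The series in $k$ converges by (6.1). Thus $\Lambda^r\lesssim\Lambda^{r-1}$, so $\Lambda\lesssim1$. ∎

## 7. Turning holomorphic functions into Dirichlet series

For $F$ holomorphic in $x>0$, let $\|F\|_*$ be the norm of $(1+w)F(w)$ in the classical space $H^1$ of the half-plane.

**Theorem 6.** *Let $(\alpha,b)$ be admissible. There is a linear map $\mathcal E$ with the following property. Suppose that $\|F\|_*<\infty$ and*
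$$e^{-n}|F'(e^{-n}+it)|^2\le\frac{c_n(t)^2\,\omega_n(t)}{(1+t^2)^2}\qquad(n\ge1,\ t\in\mathbb R),\tag{7.1}$$
*where $c_n\ge0$, the measures $\omega_n\,dt$ are $\alpha$-dimensional, and the right side of (7.2) is finite. Then $\mathcal EF\in\mathcal H^p$, and*
$$\|\mathcal EF\|_p^p\lesssim\sum_ne^{-bn}\int c_n^p\,\omega_n\,dt,\tag{7.2}$$
$$|(\mathcal EF-F)^{(k)}(w)|\lesssim(1+|w|)\|F\|_*\qquad(x>0,\ k=0,1,2).\tag{7.3}$$
*The coefficients of $\mathcal EF$ at $d=\ell_1^m$, $m\ge2$, vanish.*

*Proof.* Write $F(w)=\int_0^\infty\varphi(\xi)e^{-w\xi}d\xi$, where $|\varphi|+|\varphi'|\lesssim\|F\|_*$. Choose $\psi\in C_c^\infty((C_0+1,\infty))$ with $\sum_{n\in\mathbb Z}\psi(e^{-n}\xi)=1$ for $\xi>0$. Let $\varphi_n(\xi)=\varphi(\xi)\psi(e^{-n}\xi)$, and let $F_n$ be its Laplace transform. Define
$$\mathcal EF(w)=\sum_{n\ge1}\sum_d\pi_n(d)\sum_\ell\frac{\log\ell}\ell\,\varphi_n(\log (d\ell))\,(d\ell)^{-w}.$$
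In each nonzero term $\log\ell>e^n$, so $\ell$ exceeds every prime factor of $d$. This proves the last assertion.

*Proof of (7.2).* It suffices to treat finite sets of $n$, since the same estimate then gives convergence in $\mathcal H^p$. The Bohr lift is
$$\sum_\ell\chi(\ell)\frac{\log\ell}{\sqrt\ell}\sum_nH_n(\log\ell),\qquad H_n(\xi)=\sum_d\pi_n(d)\sqrt d\,\chi(d)\varphi_n(\xi+\log d).$$
This is a sum of martingale differences, ordered by $\ell$. By Burkholder's inequality, its $p$th moment is $\lesssim\mathbb E\mathcal S^r$, where $\mathcal S$ is the sum of the squared moduli of the differences.

The function $H_n$ is supported where $\xi\asymp e^n$, and its Fourier transform is $F_n(it)g_n(t)$. Using (1.1), Sobolev's inequality on unit intervals, and Plancherel's theorem, we get
$$\mathcal S\lesssim\sum_ne^n\int(|H_n|^2+|H_n'|^2)\,d\xi\lesssim\sum_ne^n\int(1+t^2)|F_n(it)|^2|g_n(t)|^2dt.$$

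Let $\kappa$ be the Schwartz function with $\int\kappa(\tau)e^{i\tau\xi}d\tau=-\psi(\xi)e^\xi/\xi$. Then
$$F_n(it)=e^{-n}\int\kappa(\tau)F'\big(e^{-n}+i(t-e^{-n}\tau)\big)d\tau .$$
By the Cauchy–Schwarz inequality and (7.1),
$$\mathcal S\lesssim\int|\kappa(\tau)|(1+\tau^2)^2\sum_n\int(c_n^2\omega_n)(t-e^{-n}\tau)\frac{|g_n(t)|^2}{1+t^2}\,dt\,d\tau.$$
The translated measures remain $\alpha$-dimensional. Minkowski's inequality and Proposition 3 now give (7.2).

*Proof of (7.3).* Put $G(\xi)=\xi^k\varphi_n(\xi)e^{-w\xi}$. Then $\int|G'|\lesssim e^{3n}(1+|w|)\|F\|_*$. For $d$ in the support of $\pi_n$, partial summation with (1.1) gives
$$\Big|\sum_\ell\frac{\log\ell}\ell G(\log (d\ell))-\int G\Big|\lesssim e^{-4n}\int|G'|\lesssim e^{-n}(1+|w|)\|F\|_*.$$
Average over $d$ and sum over $n\ge1$. The remainder $F-\sum_{n\ge1}F_n$ is the Laplace transform of a function that is $O(\|F\|_*)$ and has fixed compact support. So it also obeys (7.3). ∎

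## 8. The constructive halves of Theorems B, C and D

### 8.1. Sharpness in Theorem B

By (5.1), $\gamma_p<1/2$, so we may assume that $\gamma_p<\gamma<1$. Choose $z$ slightly above $1/\alpha_p$ and $b$ slightly below $h(z)$, so that $(1-b)/p<\gamma$. Then $(1,b)$ is admissible.

Apply Theorem 6 to $F(w)=(1+w)^{-3}\exp(-e^mw)$, with
$$\omega_n=e^n,\qquad c_n(t)=\frac{C}{1+|t|}\,e^{m-n}\exp(-e^{m-n}).$$
We get $\|\mathcal EF\|_p\lesssim e^{m(1-b)/p}$. By (7.3), the boundary values of $\mathcal EF-F$ are bounded in $C^1[0,1]$, uniformly in $m$. Those of $F$ have $W^{\gamma,2}(0,1)$ norm $\gtrsim e^{m\gamma}$.

So the boundary map is unbounded from $\mathcal H^p$ to $W^{\gamma,2}(0,1)$. By the closed graph theorem, some $f\in\mathcal H^p$ has boundary values outside that space. ∎

### 8.2. The positive half of Theorem C

Let $\sum x_u^\beta<\infty$ with $\beta<\beta_p$, and fix $b\in(\beta,\beta_p)$. Then $(\beta,b)$ is admissible, with $z=e^{1-\alpha_p}$. Put
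$$G(w)=\prod_u\Big(1-\Big(\frac{2x_u}{w+\bar w_u}\Big)^\beta\Big).$$
This function vanishes on the sequence.

*An estimate for $G$.* Let $\mathcal D$ be the Hilbert space with reproducing kernel $(w+\bar w')^{-\beta}$. Its elements are the Laplace transforms of functions $\varphi$, with squared norm a constant multiple of $\int|\varphi|^2\xi^{1-\beta}d\xi$.

Each factor of $G$ is a contractive multiplier of $\mathcal D$. Indeed, in the variable $\zeta=(w-w_u)/(w+\bar w_u)$ the factor is
$$\phi(\zeta)=1-(1-\zeta)^\beta=\sum_{k\ge1}q_k\zeta^k,\qquad q_k>0,\quad\sum q_k=1.$$
Up to a factor $a(w)\overline{a(w')}$, the kernel is $1/(1-\phi(\zeta\bar\zeta'))$. By the Cauchy–Schwarz inequality, $\phi(\zeta\bar\zeta')-\phi(\zeta)\overline{\phi(\zeta')}$ is positive semidefinite. Hence so is $(1-\phi(\zeta)\overline{\phi(\zeta')})/(1-\phi(\zeta\bar\zeta'))$, which is the multiplier criterion.

It follows that $G$ is a contractive multiplier, that $|G|\le1$, and that $|1-G(w)|\lesssim(1+|w|)^{-\beta}$.

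By Plancherel's theorem, $x\int|H'(x+it)|^2dt\lesssim x^{-\beta}\|H\|_{\mathcal D}^2$ for $H\in\mathcal D$. Given an interval $I$ with centre $t_I$, apply this to $k_I$ and $Gk_I$, where
$$k_I(w)=\Big(\frac{|I|}{w+|I|-it_I}\Big)^\beta,\qquad\|k_I\|^2_{\mathcal D}\asymp|I|^\beta .$$
Since $G'k_I=(Gk_I)'-Gk_I'$, we obtain
$$x\int_I|G'(x+it)|^2dt\lesssim(|I|/x)^\beta\qquad(x\le|I|).\tag{8.1}$$

*Removing the error term.* Let $\mathcal Y$ be the Banach space of holomorphic functions in $x>0$ with norm
$$\|H\|_{\mathcal Y}=\sup(1+|w|)^{-2}(|H|+|H'|).$$
Fix an integer $N$ with $\beta(N-1)\ge5$, and put $F_H=H(1-G)^N$. Then
$$\|F_H\|_*\lesssim\|H\|_{\mathcal Y},\qquad|F_H'|\lesssim\|H\|_{\mathcal Y}(1+|w|)^{-3}(1+|G'|).$$
By (8.1), Theorem 6 applies with
$$\omega_n(t)=c\,e^{-n}\big(1+|G'(e^{-n}+it)|^2\big),\qquad c_n(t)=\frac{C\|H\|_{\mathcal Y}}{1+|t|}.$$
The sum in (7.2) converges because $b>\beta$.

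By (7.3) and the Arzelà–Ascoli theorem, $\mathcal KH=\mathcal EF_H-F_H$ defines a compact operator on $\mathcal Y$. So the range of $\mathrm{Id}+\mathcal K$ has finite codimension. It therefore contains a nonzero linear combination $D$ of the functions $\ell_1^{-mw}$, $m\ge2$. Write $D=H+\mathcal KH$. Then
$$f=D-\mathcal EF_H=H\big(1-(1-G)^N\big)$$
belongs to $\mathcal H^p$ and vanishes wherever $G$ does. Its coefficients at $\ell_1^m$, $m\ge2$, are those of $D$. Its Dirichlet series converges absolutely for $x>0$, since $f\in\mathcal H^2$. Hence $f\not\equiv0$. ∎

### 8.3. Sufficiency in Theorem D

Let $S$ be separated and satisfy (1.2) with some $0<\alpha<\alpha_p$. Then $(\alpha,1)$ is admissible and $\sum x_u<\infty$. Let $X$ be the sequence space with norm $\|a\|^p=\sum|a_u|^px_u$. Put
$$\Omega(w)=\sum_u\frac{x\,x_u}{|w+\bar w_u|^2},\qquad\rho_u(w)=\frac{x_u}{|w+\bar w_u|}.$$

*A classical solution.* We first claim that
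$$\frac1x\int_I\Omega(x+it)\,dt\lesssim(|I|/x)^\alpha\qquad(|I|\ge x).\tag{8.2}$$
Consider the points with $\delta<x_u\le2\delta$, for dyadic $\delta$, and tile $\mathbb R$ by intervals of length $\max(|I|,\delta)$. By (1.2), these points contribute $O\big(\min(1,\delta/x)(|I|/\delta)^\alpha\big)$ if $\delta\le|I|$, and $O(|I|/\delta)$ otherwise. Summing over $\delta$ proves (8.2), since $0<\alpha<1$.

Taking $|I|=x$ shows that $\Omega$ is bounded. Let
$$B_u(w)=\prod_{v\ne u}\frac{w-w_v}{w+\bar w_v}.$$
Boundedness of $\Omega$ and separation give $\inf_u|B_u(w_u)|>0$. Also $x|B_u'|\le2\Omega$. Therefore the functions
$$F_u(w)=\frac{B_u(w)}{B_u(w_u)}\Big(\frac{2x_u}{w+\bar w_u}\Big)^6$$
equal $1$ at $w_u$, vanish at the other points, and satisfy
$$\|F_u\|_*\lesssim x_u,\qquad x|F_u'|\lesssim\Omega\rho_u^5\lesssim\frac{\Omega\rho_u^3}{1+t^2}.$$

*Passing to $\mathcal H^p$.* For finitely supported $a$, put $F_a=\sum a_uF_u$. Then $\|F_a\|_*\lesssim\|a\|$. With $x=e^{-n}$ and $w=x+it$, condition (7.1) holds for
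$$\omega_n(t)=c\,\Omega(w)/x,\qquad c_n(t)=C\sum_u|a_u|\rho_u(w)^3.$$

Choose $0<\epsilon<1$ with $\epsilon(p-1)<1-\alpha$. By separation, the points with $x_u\asymp\delta$ contribute $O(\min(1,\delta/x)^2)$ to $\sum\rho_u^3$. Hence $\sum_u\rho_u^3(x/x_u)^\epsilon\lesssim1$, and Hölder's inequality gives
$$c_n^p\lesssim\sum_u|a_u|^p\rho_u^3\,(x_u/x)^{\epsilon(p-1)}.$$
By (8.2), $\int\rho_u^3\omega_n\,dt$ is $O((x_u/x)^\alpha)$ if $x\le x_u$, and $O((x_u/x)^3)$ otherwise. Summing the two geometric series gives
$$\sum_ne^{-n}\int c_n^p\,\omega_n\,dt\lesssim\sum_u|a_u|^px_u.$$
So $a\mapsto\mathcal EF_a$ extends to a bounded operator from $X$ to $\mathcal H^p$.

*Removing the error term.* By (7.3), the values of $\mathcal EF_a$ on $S$ are $a+\mathcal Ka$, where $\sup_u|(\mathcal Ka)_u|\lesssim\|a\|$. Since $\sum x_u<\infty$, the operator $\mathcal K$ is compact on $X$. Let $X_0\subset X$ consist of the sequences that can be interpolated in $\mathcal H^p$. It contains the range of $\mathrm{Id}+\mathcal K$, which is closed and of finite codimension. Thus $X_0$ is closed.

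It remains to show that $X_0$ is dense. Suppose that a bounded functional $a\mapsto\sum a_ub_ux_u$ annihilates $X_0$. Then $\sum|b_u|x_u<\infty$, and
$$\xi\mapsto\sum_vb_vx_ve^{-\xi w_v}$$
is an entire function of exponential type vanishing at every $\log\ell$. By (1.1), the number of these zeros grows exponentially. So the function vanishes identically.

Each $F_u$ is the Laplace transform of a bounded function. Hence $\sum_vb_vx_vF_u(w_v+\eta)=0$ for every $\eta>0$. Letting $\eta\to0$ gives $b_u=0$, by dominated convergence. Therefore $X_0=X$. ∎

## References

[AM] V. Allu and D. K. Mondal, *Local Nevanlinna embedding for Hardy space of Dirichlet series below critical exponent*, arXiv:2610.25002.

[Ba] F. Bayart, *Hardy spaces of Dirichlet series and their composition operators*, Monatsh. Math. 136 (2002).

[BS] A. Bondarenko and K. Seip, *Helson's problem for sums of a random multiplicative function*, Mathematika 62 (2016).

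[C+] B. Chen, X. Fang, F. Guo, S. Hou, Y. Shao and Q. Zhou, *The local embedding problem for Hardy spaces of Dirichlet series*, arXiv:2609.11560.

[CG] B. J. Cole and T. W. Gamelin, *Representing measures and Hardy spaces for the infinite polydisk algebra*, Proc. London Math. Soc. 53 (1986).

[DS] A. Defant and I. Schoolmann, *$\mathcal H_p$-theory of general Dirichlet series*, J. Fourier Anal. Appl. 25 (2019).

[FZ] M. Fang and O. Zeitouni, *Slowdown for time inhomogeneous branching Brownian motion*, J. Stat. Phys. 149 (2012).

[Fo] K. Ford, *Extremal properties of product sets*, Proc. Steklov Inst. Math. 303 (2018).

[Ha] A. J. Harper, *Moments of random multiplicative functions, I*, Forum Math. Pi 8 (2020).

[HLS] H. Hedenmalm, P. Lindqvist and K. Seip, *A Hilbert space of Dirichlet series and systems of dilated functions in $L^2(0,1)$*, Duke Math. J. 86 (1997).

[OSa] J.-F. Olsen and E. Saksman, *On the boundary behaviour of the Hardy spaces of Dirichlet series and a frame bound estimate*, J. Reine Angew. Math. 663 (2012).

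[OSe] J.-F. Olsen and K. Seip, *Local interpolation in Hilbert spaces of Dirichlet series*, Proc. Amer. Math. Soc. 136 (2008).

[Pe] K.-M. Perfekt, *A Fejér–Riesz inequality for Dirichlet series*, arXiv:2609.03855.

[SS] E. Saksman and K. Seip, *Some open questions in analysis for Dirichlet series*, arXiv:1601.01616.

[Se] K. Seip, *Zeros of functions in Hilbert spaces of Dirichlet series*, Math. Z. 274 (2013).

[ShS] H. S. Shapiro and A. L. Shields, *On the zeros of functions with finite Dirichlet integral and some related function spaces*, Math. Z. 80 (1962).
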